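# Uniqueness of positive solitary waves for coupled cubic Schrödinger systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimensions one and two an attractive cubic Schrödinger system has, up to symmetries, at most one positive solution with prescribed masses. The number of components, the coupling constants and the masses are arbitrary, and harmonic traps are allowed. If the coupling matrix is positive definite, uniqueness also holds for arbitrary prescribed frequencies. For two components we prove uniqueness and find the exact existence range outside an explicit window of couplings. For strong coupling this includes dimension three. The two general uniqueness theorems are false in dimension three. The proofs slide one solution along its dilations and compare logarithmic derivatives.

## 1. Introduction

We study the system

$$-\Delta u_i+(\omega_i|x|^2+\lambda_i)u_i=V_iu_i\quad\text{in }\mathbb R^N,\qquad V_i=\sum_{j=1}^k\beta_{ij}u_j^2,\qquad i=1,\dots,k,\tag{1}$$

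with $N\le3$. Throughout, $B=(\beta_{ij})\ne0$ is symmetric and irreducible, with nonnegative entries. (A reducible system splits into independent ones.) Either all $\omega_i=0$, the *free* case, or all $\omega_i>0$, the *trapped* case.

A *positive solution* is a solution in $\mathcal H=\{u\in H^1(\mathbb R^N)^k:\omega_i|x|u_i\in L^2\}$ with all components positive. Its *masses* are $m_i=\int u_i^2$. One may prescribe the frequencies $\lambda_i$. Alternatively one may prescribe the masses and treat the $\lambda_i$ as unknowns, which gives *normalized solutions*.

### Previous results

For one free equation, uniqueness is Kwong's theorem [18]. For systems, the existence theory of normalized solutions is well developed [2, 3, 4, 13]. To my knowledge, uniqueness has been available only in explicitly solvable, essentially scalar, or perturbative situations.

- Bartsch, Li and Zou [3], whose work motivated this paper, prove uniqueness of the ground state of their limit system for the one mass ratio at which its components are proportional.
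- For (1) on the line, orbital stability is known for explicit waves with proportional components [20]. For general masses it is known for the *set* of minimizers [13, 19].
- For trapped planar condensates, uniqueness of ground states has been proved near the collapse threshold [14, 15]. The threshold for two components is studied in [21].

For prescribed frequencies and $k=2$, Sirakov [22] conjectured uniqueness when $\lambda_1=\lambda_2$, and asked for the optimal existence range when $\lambda_1\ne\lambda_2$. Wei and Yao [23] proved the conjecture for $N=1$ and for strong coupling. Chen, Liu, Wei and Yang [8] recently completed it, by an argument that depends on having two components and equal frequencies. For unequal frequencies, Ikoma [17] proved uniqueness for sufficiently small coupling. Partial results on thresholds, ground states, nonexistence and multiplicity are in [1, 10, 24].

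### Results

Put

$$K(u)=\sum_i\int|\nabla u_i|^2,\qquad P(u)=\frac12\sum_{i,j}\beta_{ij}\int u_i^2u_j^2,\qquad E=K-P+\sum_i\omega_i\int|x|^2u_i^2 .$$

Let $\mathcal M_m=\{u\in H^1(\mathbb R^N)^k:\int u_i^2\le m_i\text{ for all }i\}$. For $N=2$ define the Gagliardo–Nirenberg constant

$$\theta(m)=\inf\{K(u)/P(u):u\in\mathcal M_m,\ P(u)>0\}>0 .$$

It satisfies $\theta(cm)=\theta(m)/c$.

If $u$ solves (1), the dilation $u^s(x)=su(sx)$ solves (1) with parameters $s^2\lambda_i$ and $s^4\omega_i$, and has masses $s^{2-N}m_i$. We write

$$\zeta=u+x\cdot\nabla u,\qquad Q_i=V_i-\omega_i|x|^2-\lambda_i,\qquad (L\phi)_i=-\Delta\phi_i-Q_i\phi_i-2u_i\sum_j\beta_{ij}u_j\phi_j .$$

In the free case, uniqueness always means uniqueness up to a common translation. We set $\mathcal T=\operatorname{span}\{\partial_1u,\dots,\partial_Nu\}$ in the free case and $\mathcal T=\{0\}$ in the trapped case.

**Theorem A (prescribed masses).** *Let $m\in(0,\infty)^k$.*

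1. *If $N=1$, there is exactly one positive solution with masses $m$.*
2. *If $N=2$ and the system is free, there is one if and only if $\theta(m)=1$. It is unique up to dilation.*
3. *If $N=2$ and the system is trapped, there is one if and only if $\theta(m)>1$. It is unique.*

*In every case the solution minimizes $E$ among functions with masses $m$. It is also nondegenerate: if $\phi\in\mathcal H$ satisfies $\int u_i\phi_i=0$ and $(L\phi)_i\in\mathbb Ru_i$ for all $i$, then $\phi\in\mathcal T$ in cases 1 and 3, and $\phi\in\mathcal T+\mathbb R\zeta$ in case 2.*

**Corollary.** *In cases 1 and 3, every positive standing wave $(e^{\mathrm i\lambda_jt}u_j)_j$ of the time-dependent system is orbitally stable in the energy space, modulo the $k$ phases and, in the free case, translations.*

**Theorem B (prescribed frequencies).** *Let $N\le2$ and let $B$ be positive definite. For every $\lambda\in\mathbb R^k$, system (1) has at most one positive solution. This solution has Morse index $k$, and $\ker L=\mathcal T$.*

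For the free system with $k=2$, write $\mu_i=\beta_{ii}>0$ and $\beta=\beta_{12}>0$. Let $U_i$ be the positive radial solution of $-\Delta U_i+\lambda_iU_i=\mu_iU_i^3$, and set

$$\gamma_1=\min_{\varphi\ne0}\frac{\int|\nabla\varphi|^2+\lambda_2\varphi^2}{\int U_1^2\varphi^2},\qquad \gamma_2=\min_{\varphi\neq0}\frac{\int|\nabla\varphi|^2+\lambda_1\varphi^2}{\int U_2^2\varphi^2}.$$

Let $\Gamma$ be the closed interval with endpoints $\gamma_1,\gamma_2$. We exclude the rotation-invariant case $\mu_1=\mu_2=\beta$.

**Theorem C (Sirakov's problem).** *Let $\lambda_1\ge\lambda_2>0$, and assume one of the following:*

- *(a) $N\le2$ and $\beta\le\sqrt{\mu_1\mu_2}$;*
- *(b) $N\le3$ and $\beta\ge\mu_2\lambda_1/\lambda_2$.*

*Then a positive solution exists if and only if $\beta\notin\Gamma$. It is unique, and $\ker L=\mathcal T$.*

For $N\le2$ only the window $\sqrt{\mu_1\mu_2}<\beta<\mu_2\lambda_1/\lambda_2$ is left, and it may be empty. We do not classify solutions there, and the conclusions can fail there.

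To see this, take $N=1$ and the classical integrable coefficients $(\mu_1,\beta,\mu_2)=(8,3,1)$, $\lambda=(4,1)$. The window is $(\sqrt8,4)$ and $\Gamma=\{3\}$. For each $c>0$, the function $v>0$ given by

$$v^2=\frac4{1+\sqrt{1+16c^2}\,\cosh2x}$$

satisfies $v'^2=v^2-\frac12v^4-c^2v^6$. Hence $(cv^2,v)$ solves (1). So a continuum of positive solutions can share the same frequencies, although by Theorem A no two share the same masses.

The restriction $N\le2$ in Theorems A and B is necessary.

**Theorem D.** *Consider the free system with $N=3$ and $k=2$.*

1. *There are coefficients with $0<\beta<\min\{\mu_1,\mu_2\}$ for which two distinct positive radial solutions have the same frequencies.*
2. *There are coefficients with $0<\beta<\sqrt{\mu_1\mu_2}$ for which two distinct positive radial solutions have the same masses.*

In particular, the uniqueness theorem of [8] extends to unequal frequencies in $\mathbb R^2$ but not in $\mathbb R^3$.

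### Method

Given two solutions $u$ and $\tilde u$, all the quotients $u_i^s/\tilde u_i$ are radially decreasing when $s$ is large. We show that this property persists as $s$ decreases, so long as each $u_i^s$ has at least the mass of $\tilde u_i$. The mass inequality lets us treat each interaction term separately, which is why $k$ and $B$ play no role.

The scheme is that of the sliding method [5], applied to logarithmic derivatives. Perturbations with monotone quotient also appear in the recent uniqueness proofs for the Choquard equation [12] and a quadratic system [9]. Those proofs use spectral estimates and continuation, for a single homogeneous interaction.

## 2. Preliminaries

The three lemmas in this section use standard arguments.

**Lemma 1.** *A positive solution is smooth and decays exponentially together with its derivatives. In the free case $\lambda_i>0$. After a translation in the free case, $u$ is radial, $u_i'<0$ for $r>0$, and $Q_i(0)>0$.*

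*Proof.* Elliptic estimates give smoothness and $u\to0$ at infinity. For $N\le3$ no positive superharmonic function lies in $L^2$, so $\lambda_i>0$ in the free case. Exponential decay follows by comparison.

Symmetry follows by moving planes, as in [6]. Let $\hat u$ be the reflection of $u$ in $\{x_1=t\}$, with $t\ge0$ in the trapped case. Put $z_i=(u_i-\hat u_i)_+$ on $\{x_1>t\}$. Since $V_iu_i$ is nondecreasing in every $u_j$,

$$(-\Delta+\omega_i|x|^2+\lambda_i)(u_i-\hat u_i)\le C|u|^2\sum_jz_j .$$

Testing with $z_i$ gives, with $C$ and $R$ independent of $t$,

$$\|z\|_{H^1}^2\le C\int_{|x|<R}|z|^2\le C\,\big|\{|x|<R,\ z\ne0\}\big|^{1/2}\|z\|_{H^1}^2 .$$

So $z=0$ for large $t$. Whenever $z=0$, the strong maximum principle and irreducibility give either $u\equiv\hat u$, or $u_i<\hat u_i$ in $\{x_1>t\}$ for all $i$. In the second case the estimate lets the plane move further. In a trap the first case is impossible for $t>0$. Applying this in all directions shows that $u$ is radial and nonincreasing.

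Thus $Q_i$ is nonincreasing and negative at infinity, and $\int Q_iu_i=0$. Hence $Q_i(0)>0$ and $-r^{N-1}u_i'=\int_0^rQ_iu_i\,t^{N-1}dt>0$. ∎

From now on all solutions are centered at the origin.

**Lemma 2.** *Under the existence conditions of Theorem A, some positive solution minimizes $E$ among functions with masses $m$. In the free case it also minimizes $E$ on $\mathcal M_m$, and every nonzero nonnegative minimizer on $\mathcal M_m$ is a positive solution with masses $m$.*

*Proof.* In a trap, $E$ is coercive at masses $m$, and $\mathcal H$ embeds compactly in $L^2\cap L^4$. A nonnegative minimizer therefore exists, and it is positive by the maximum principle.

Consider the free case. Symmetric decreasing rearrangement does not increase $K$ or decrease $P$. Sets of symmetric decreasing functions that are bounded in $H^1$ are precompact in $L^4$.

For $N=1$, $E$ is coercive on $\mathcal M_m$ with negative infimum, so it has a nonzero minimizer $u\ge0$. For $N=2$, we minimize $K$ on $\mathcal M_m\cap\{P=1\}$. By dilation the minimum is $\theta(m)=1$. This again gives a nonzero minimizer $u\ge0$ of $E$ on $\mathcal M_m$, with $E(u)=0$.

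Let $u$ be any nonzero nonnegative minimizer, so that $P(u)>0$. Suppose $V_i\not\equiv0$ and $\int u_i^2<m_i$. Then $-\Delta u_i=V_iu_i$, which forces $u_i=0$. As $N\le2$, some $\varphi\in H^1$ has $\int|\nabla\varphi|^2-V_i\varphi^2<0$. Replacing $u_i$ by a small multiple of $\varphi$ lowers $E$, a contradiction.

So $V_i\not\equiv0$ implies $\int u_i^2=m_i$. By irreducibility all the constraints are saturated. ∎

**Lemma 3.** *At a positive solution, an element of $\ker L$ that is orthogonal to the radial functions belongs to $\mathcal T$.*

*Proof.* Consider a spherical harmonic with eigenvalue $\kappa\ge N-1$. For $N=1$, consider odd functions and put $\kappa=0$. Let $y_i=-u_i'>0$. Differentiating (1) in $r$ and integrating by parts shows that the form of $L$ on the radial profiles $y_if_i$ is

$$\sum_i\int\Big[y_i^2f_i'^2+\Big(\frac{\kappa-N+1}{r^2}y_i^2+2\omega_iru_iy_i\Big)f_i^2\Big]+\sum_{i,j}\beta_{ij}\int u_iu_jy_iy_j(f_i-f_j)^2,$$

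with measure $r^{N-1}dr$. This holds for $f_i\in C_c^\infty(0,\infty)$. By density and Fatou's lemma it is a lower bound in general. It vanishes for $f\neq0$ only if $\kappa=N-1$, the system is free, and all $f_i$ equal the same constant. ∎

## 3. The sliding principle

We treat differences of solutions and solutions of the linearized equation together. Fix positive radial functions $\tilde u_i$ with $\tilde p_i:=-\tilde u_i'/\tilde u_i>0$ for $r>0$.

A *difference* consists of exponentially decaying functions $X_i,\rho_i\in C^1[0,\infty)$, with $\rho_i$ positive and strictly decreasing, and constants $\delta_i\in\mathbb R$, $\eta_i\ge0$. With the notation

$$d\nu_i=\rho_i\,r^{N-1}dr,\qquad Y_i=\sum_j\beta_{ij}X_j-\delta_i-\eta_ir^2,\qquad J_i(r)=\int_0^rY_i\,d\nu_i,$$

we require that

$$J_i(\infty)=0,\qquad \operatorname{sign}\,(X_i/\tilde u_i^2)'=-\operatorname{sign}J_i\quad\text{on }(0,\infty).\tag{2}$$

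**Nonlinear differences.** Let $u,\tilde u$ be positive solutions with the same $B$ and with parameters $(\lambda,\omega)$, $(\tilde\lambda,\tilde\omega)$. When $s^4\omega_i\ge\tilde\omega_i$ for all $i$, take

$$X_i=(u_i^s)^2-\tilde u_i^2,\qquad\rho_i=u_i^s\tilde u_i,\qquad\delta_i=s^2\lambda_i-\tilde\lambda_i,\qquad\eta_i=s^4\omega_i-\tilde\omega_i.\tag{3}$$

Then $Y_i(r)=s^2Q_i(sr)-\tilde Q_i(r)$. The Wronskian identity gives $J_i=-r^{N-1}\tilde u_i^2\,(u_i^s/\tilde u_i)'$, so (2) holds.

**Linear differences.** Let $\tilde u=u$, and let $\phi\in\mathcal H$ be radial with $(L\phi)_i=-(\delta_i+\eta_ir^2)u_i$. Take $X_i=2u_i\phi_i$ and $\rho_i=u_i^2$. Then $-\Delta\phi_i-Q_i\phi_i=Y_iu_i$, so $J_i=-r^{N-1}u_i^2(\phi_i/u_i)'$ and (2) holds.

Differentiating the equation for $u^s$ at $s=1$ shows that $\zeta$ is an example:

$$(L\zeta)_i=-(2\lambda_i+4\omega_ir^2)u_i,\qquad 2\int u_i\zeta_i=(2-N)m_i.\tag{4}$$

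A difference is *ordered* if all $J_i\ge0$, that is, if all $X_i/\tilde u_i^2$ are nonincreasing. It is *strict* if, for every $i$,

$$Y_i(0)>0,\qquad J_i>0\ \text{ on }(0,\infty),\qquad \lim_{r\to\infty}Y_i\in[-\infty,0).\tag{5}$$

**Lemma 4.** *Let a difference depend continuously on a parameter in an interval, with $X_i,\rho_i$ varying continuously in the uniform norm. If every ordered member is strict, then either all members are ordered or none is.*

*Proof.* The set of ordered members is closed. Near a strict member there are fixed $0<r_0<R$ such that $Y_i>0$ on $[0,r_0]$, $J_i>0$ on $[r_0,R]$, and $Y_i<0$ on $[R,\infty)$. Since $J_i(0)=J_i(\infty)=0$, these nearby members are ordered. So the set is also open. ∎

**Lemma 5.** *Assume that $u$ is trapped if $\tilde u$ is. Then (3) is ordered for all large $s$. If $\tilde u$ is free, then (3) is not ordered for small $s>0$.*

*Proof.* There are $R,c,C>0$ with $Q_i\le-c(1+\omega_ir^2)$ for $r\ge R$, and $\tilde Q_i\ge-C(1+\omega_ir^2)$ everywhere. For large $s$ it follows that $Y_i<0$, and hence $J_i>0$, on $[R/s,\infty)$.

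By Lemma 1, $p_i:=-u_i'/u_i\ge c'r$ on $[0,R]$ for some $c'>0$. Also $\tilde p_i\le C'r$ on $[0,1]$. So for large $s$ and $r\le R/s$,

$$J_i=r^{N-1}\rho_i\big(sp_i(sr)-\tilde p_i(r)\big)\ge r^N\rho_i\,(c's^2-C')\ge0 .$$

For small $s$ we have $Y_i(0)=s^2Q_i(0)-\tilde Q_i(0)<0$, so $J_i<0$ near $0$. ∎

The next lemma is the key step.

**Lemma 6.** *Consider an ordered difference with $\int_{\mathbb R^N}X_j\ge0$ for all $j$. Suppose that all $\eta_i>0$, or that $X\not\equiv0$. Then the difference is strict.*

*Proof.* Let $c_{ij}$ be the mean of $X_j$ with respect to $\nu_i$, and let $d_i$ be the mean of $r^2$. Since $Y_i$ has mean zero,

$$Y_i=\sum_j\beta_{ij}(X_j-c_{ij})+\eta_i(d_i-r^2).\tag{6}$$

Suppose $X_j\not\equiv0$. The function $X_j/\tilde u_j^2$ is nonincreasing and $\int X_j\ge0$. Hence $\{X_j>0\}=[0,r_j)$ for some $r_j\in(0,\infty]$. On this interval $X_j$ is strictly decreasing, because $\tilde u_j$ is. With $\rho_i(\infty)=0$,

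$$\int_{\mathbb R^N}X_j\rho_i=\int_{\mathbb R^N}X_j\big(\rho_i-\rho_i(r_j)\big)+\rho_i(r_j)\int_{\mathbb R^N}X_j>0 .$$

Thus $0<c_{ij}<X_j(0)$. Therefore $X_j-c_{ij}$ is positive at $0$, changes sign exactly once, and has a negative limit. Its $\nu_i$-mean is zero, so

$$\int_0^r(X_j-c_{ij})\,d\nu_i>0\qquad\text{for all }r\in(0,\infty).$$

The function $d_i-r^2$ has the same properties.

By (6), condition (5) holds for the index $i$ if $\eta_i>0$. It also holds if $\beta_{ij}>0$ for some $j$ with $X_j\not\equiv0$, and in that case $X_i\not\equiv0$ by (2). Irreducibility finishes the proof. ∎

## 4. Proof of Theorem A and the Corollary

**Uniqueness in cases 1 and 3.** Let $u,\tilde u$ be positive solutions with the same masses and the same $\omega$. For $s>1$ the difference (3) has

$$\int X_j=(s^{2-N}-1)m_j\ge0,\qquad\eta_i=(s^4-1)\omega_i .$$

If $N=1$, then $X\not\equiv0$. In a trap, all $\eta_i>0$. By Lemmas 4–6, the difference is ordered for every $s>1$.

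Letting $s\downarrow1$ shows that each $u_i/\tilde u_i$ is nonincreasing. Exchanging $u$ and $\tilde u$ shows that it is constant. The masses agree, so $u=\tilde u$.

**Case 2 and the existence conditions.** Let $N=2$. Let $\tilde u$ be a free solution, and let $u$ be a free or trapped solution with $m_j\ge\tilde m_j$ for all $j$. Then $\int X_j\ge0$ for every $s>0$. By Lemmas 4 and 5, some member of (3) is ordered but not strict. By Lemma 6,

$$u\text{ is free, and }u^s=\tilde u\text{ for some }s>0.\tag{7}$$

Given $m$, Lemma 2 provides a free solution $w$ with masses $\theta(m)m$. The vectors $m$ and $\theta(m)m$ are comparable. So by (7), any free solution with masses $m$ is a dilation of $w$, and then $\theta(m)=1$. Also by (7), no trapped solution has masses $m$ if $\theta(m)\le1$.

Lemma 2 now gives existence and minimality in all three cases. In case 2, note that dilations preserve the minimal value $E=0$.

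**Nondegeneracy.** By Lemma 3 we may assume that $\phi$ is radial. Apply Lemmas 4–6 to (3) with $\tilde u=u$ and $s>1$, where $X_i(0)>0$. Each $u_i^s/u_i$ is then nonincreasing. Differentiating at $s=1$ shows that $\zeta$ defines an ordered linear difference.

In case 2 we may assume $\phi\notin\mathbb R\zeta$. Consider the linear differences defined by $\sigma\zeta+(1-\sigma)\phi$ for $0<\sigma\le1$. By (4) they have

$$\int X_j=\sigma(2-N)m_j,\qquad\eta_i=4\sigma\omega_i .$$

Lemma 6 applies in each of the three cases, so by Lemma 4 all these differences are ordered. Letting $\sigma\downarrow0$ shows that $\phi_i/u_i$ is nonincreasing. The same holds for $-\phi$. Hence $\phi_i/u_i$ is constant, and $\int u_i\phi_i=0$ gives $\phi=0$. ∎

**Proof of the Corollary.** The modulus of a complex minimizer is a nonnegative minimizer, so it is the solution of Theorem A. Each component is then a ground state of $-\Delta-Q_j$ and has constant phase. Thus the minimizers form a single orbit. By the argument of Cazenave and Lions [7], it suffices to prove precompactness, modulo translations in the free case, of sequences $f^n$ whose masses tend to $m$ and whose energies tend to the minimum $e$.

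In a trap this follows from coercivity and the compact embedding.

On the free line $e<0$, so the sequence does not vanish in $L^4$. After translations and passing to a subsequence, $f^n\rightharpoonup f\ne0$. Put $g^n=f^n-f$. By the Brezis–Lieb lemma, the masses and the energy split asymptotically between $f$ and $g^n$.

Let $*$ denote the symmetric decreasing rearrangement of the modulus. We may assume $(g^n)^*\to g$ in $L^4$. Put $w_i=((f_i^*)^2+g_i^2)^{1/2}$. Then $w\in\mathcal M_m$, and the inequality $|\nabla\sqrt{a^2+b^2}|^2\le|\nabla a|^2+|\nabla b|^2$ gives

$$E(w)\le e-\sum_{i,j}\beta_{ij}\int(f_i^*)^2g_j^2 .$$

By Lemma 2 the sum vanishes and $w$ has masses $m$. Nonzero symmetric decreasing functions overlap. So $f_i\ne0$ and $\beta_{ij}>0$ imply $g_j=0$, and hence $\|f_j\|_2^2=m_j$. By irreducibility $f$ has masses $m$. Thus $f^n\to f$ in $L^2\cap L^4$, and convergence of the energies gives convergence in $H^1$. ∎

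## 5. Proofs of Theorems B and C(a)

Fix $\lambda$ and put $A(v)=E(v)+\sum_i\lambda_i\int v_i^2$. For $L^2$-normalized functions $\varphi_1,\dots,\varphi_k$, the function

$$a_\varphi(n)=A(\sqrt{n_1}\varphi_1,\dots,\sqrt{n_k}\varphi_k),\qquad n\in[0,\infty)^k,$$

is a quadratic polynomial. Its Hessian is $-M_\varphi$, where $M_\varphi=(\beta_{ij}\int\varphi_i^2\varphi_j^2)_{ij}$. This matrix is positive definite or semidefinite whenever $B$ is.

Let $u$ be a positive solution with masses $m$, and let $\varphi_i=u_i/\sqrt{m_i}$. Then $\nabla a_\varphi(m)=0$ by (1).

For this $\varphi$, the matrix $M_\varphi$ is positive definite also in the borderline case $\beta^2=\mu_1\mu_2$ of Theorem C(a). Otherwise the Cauchy–Schwarz inequality gives $\varphi_1=\varphi_2$. Then $Q_1=Q_2$, and so $V_1=V_2$. Since $\mu_2V_1=\beta V_2$, this is the excluded case $\mu_1=\mu_2=\beta$.

Consequently, if $\tilde u$ minimizes $E$ at its own masses $\tilde m\neq m$, then

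$$A(\tilde u)\le a_\varphi(\tilde m)<a_\varphi(m)=A(u).\tag{8}$$

**Uniqueness.** By Theorem A, every positive solution minimizes $E$ at its own masses. Applying (8) in both directions shows that two positive solutions with the same frequencies have the same masses. By Theorem A they coincide. In case 2 the frequencies fix the dilation.

**Index and kernel.** By minimality, the form of $L$ is nonnegative on $T=\{\phi:\int u_i\phi_i=0\text{ for all }i\}$. On the complementary $k$-dimensional space $\{(c_iu_i)_i\}$ it equals $-2\sum\beta_{ij}c_ic_j\int u_i^2u_j^2$, which is negative definite. So the index is $k$.

If $L\phi=0$, the form takes the same value on the two parts of $\phi$ in this decomposition. Hence $\phi\in T$. Theorem A and $L\zeta\ne0$ give $\phi\in\mathcal T$. This proves Theorem B, and the uniqueness and kernel statements in Theorem C(a).

**Nonexistence for $\beta\in\Gamma$ under (a).** Suppose that $\beta\ge\gamma_1$; the case $\beta\ge\gamma_2$ is symmetric. Let $u$ be a positive solution, and put $\tilde u=(U_1,0)$. By Theorem A with $k=1$, inequality (8) applies to $\tilde u$.

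Let $\tilde\varphi_1=U_1/\|U_1\|_2$, and let $\tilde\varphi_2$ be a normalized minimizer for $\gamma_1$. The function $a_{\tilde\varphi}$ is concave, and

$$\partial_1a_{\tilde\varphi}(\tilde m)=0,\qquad\partial_2a_{\tilde\varphi}(\tilde m)=(\gamma_1-\beta)\int U_1^2\tilde\varphi_2^2\le0 .$$

Hence $A(u)\le a_{\tilde\varphi}(m)\le a_{\tilde\varphi}(\tilde m)=A(\tilde u)$, which contradicts (8).

**Existence for $\beta\notin\Gamma$ and $N\le2$.** This is essentially known [1]. We give a short proof that is valid for all $\beta>0$.

For $t\in[0,1]$ put $m=(t,1-t)$. If $N=1$, let $u(t)$ be the symmetric decreasing minimizer of $E$ on $\mathcal M_m$. If $N=2$, let $u(t)=K(v)^{1/2}v$, where $v$ is the symmetric decreasing minimizer of $K$ on $\mathcal M_m\cap\{P=1\}$. These minimizers are unique by Lemma 2 and Theorem A, applied with $k=1$ at the endpoints.

The minimal values are upper semicontinuous in $t$, as one sees by multiplying components by constants close to $1$. Compactness and uniqueness then make $t\mapsto u(t)$ continuous in $L^4$. Therefore the numbers $\lambda_i(t)=-\inf\operatorname{spec}(-\Delta-V_i(t))$ are continuous on $[0,1]$. They are positive because $N\le2$.

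Put $\ell(t)=\lambda_2(t)/\lambda_1(t)$. By scaling, $\gamma_1-\beta$ has the sign of $\lambda_2/\lambda_1-\ell(1)$, and $\gamma_2-\beta$ has the sign of $\ell(0)-\lambda_2/\lambda_1$. So if $\beta\notin\Gamma$, the ratio $\lambda_2/\lambda_1$ lies strictly between $\ell(0)$ and $\ell(1)$. It equals $\ell(t)$ for some $t\in(0,1)$, and a dilation of $u(t)$ is the required solution. ∎

## 6. Proof of Theorem C(b)

Assume (b), so that $\beta\ge\mu_2$. Put $D=\beta^2-\mu_1\mu_2$.

**Lemma 7.** *If $u$ is a positive solution, then $D>0$ and $u_1/u_2$ is nonincreasing.*

*Proof.* We have $\mu_2Q_1-\beta Q_2=-Du_1^2+\beta\lambda_2-\mu_2\lambda_1$. The operator $-\Delta-Q_1$ is nonnegative, since it annihilates $u_1>0$. Testing it with $u_2$ gives

$$0\le(\mu_2-\beta)\int|\nabla u_2|^2+D\int u_1^2u_2^2-(\beta\lambda_2-\mu_2\lambda_1)\int u_2^2 .$$

If $D\le0$, this forces $\beta=\mu_2$ and $D=0$, which is the excluded case.

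Next let

$$W(r)=-r^{N-1}u_2^2(u_1/u_2)'=\int_0^r(Q_1-Q_2)u_1u_2\,t^{N-1}dt .$$

Then $W(0)=W(\infty)=0$, and

$$Q_1-Q_2=(\mu_1-\beta)u_1^2+(\beta-\mu_2)u_2^2-(\lambda_1-\lambda_2).$$

If $\mu_1\ge\beta$, this function is nonincreasing, so $W\ge0$.

If $\mu_1<\beta$, suppose that $(a,b)$ is a maximal interval on which $W<0$. There $u_1/u_2$ increases, so $(Q_1-Q_2)/u_2^2$ decreases. As $W(a)=0$, the derivative $W'$ is negative at points arbitrarily close to $a$. It is therefore negative on all of $(a,b)$, which contradicts $W(b)=0$. ∎

The next lemma replaces Lemma 6. It needs no information on masses.

**Lemma 8.** *Let $D>0$ and $\tilde p_1\ge\tilde p_2$. Consider an ordered difference such that $\rho_1/\rho_2$ is nonincreasing, $\eta_i=0$, $\delta_i>0$ and $\beta\delta_2\ge\mu_2\delta_1$. Then the difference is strict.*

*Proof.* We have $Y_i(\infty)=-\delta_i<0$. Integrating by parts, using $J_i\ge0$ and the monotonicity of $\rho_1/\rho_2$, gives

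$$\int_0^rY_2\,d\nu_1\ge0,\qquad\int_r^\infty Y_1\,d\nu_2\le0\qquad(r\ge0).\tag{9}$$

The boundary term at infinity vanishes because $J_1(R)\rho_2(R)/\rho_1(R)\le\int_R^\infty|Y_1|\,d\nu_2$. From the definition of $Y_i$,

$$\beta Y_2-\mu_2Y_1\le DX_1,\qquad Z:=\beta Y_1-\mu_1Y_2=DX_2-\beta\delta_1+\mu_1\delta_2.\tag{10}$$

Since the difference is ordered, $X_j'\le-2\tilde p_jX_j$. Hence

$$Y_i'\le-2\tilde p_2\,(Y_i+\delta_i)\qquad\text{wherever }X_1\ge0.\tag{11}$$

*Step 1: if $r_0\ge0$ and $J_2(r_0)=0$, then $X_1(r_0)>0$.* Otherwise $X_1\le0$ on $[r_0,\infty)$. Integrate the inequality in (10) over this interval against $\nu_2$, and use (9). This gives $\int_{r_0}^\infty X_1\,d\nu_2\ge0$, so $X_1\equiv0$ there. By (2), $Y_1\equiv0$ there as well, contradicting $Y_1(\infty)<0$.

*Step 2: $Y_i(0)>0$.* Step 1 gives $X_1(0)>0$. Since $J_i\geq0$, we have $Y_i(0)\ge0$. If $Y_i(0)=0$, then (11) gives $Y_i<0$ for small $r>0$, contradicting $J_i\ge0$.

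*Step 3: $J_i>0$ on $(0,\infty)$.* Suppose $J_i(r_0)=0$ with $r_0>0$. This is a minimum of $J_i$, so $Y_i(r_0)=0$ and $Y_i'(r_0)\ge0$. By (11), $X_1(r_0)<0$. By Step 1, $i=1$.

From $Y_1(r_0)=0$ we now get $X_2(r_0)>0$. By (10), $Y_2(r_0)<0$, so $Z(r_0)>0$. The function $X_2$ is positive and decreasing on $[0,r_0]$, so $Z>0$ on that interval. Then (9) gives

$$0<\int_0^{r_0}Z\,d\nu_1=\beta J_1(r_0)-\mu_1\int_0^{r_0}Y_2\,d\nu_1\le0,$$

a contradiction. ∎

**Uniqueness.** Let $u,\tilde u$ be positive solutions with the same frequencies. For $s>1$ the difference (3) has $\delta_i=(s^2-1)\lambda_i$. By Lemma 7, Lemma 8 applies whenever this difference is ordered. Lemmas 4 and 5 show that it is ordered for all $s>1$.

As in Section 4, each $u_i/\tilde u_i$ is therefore constant. At $s=1$ this gives $BX=Y=0$. Since $\det B=-D\ne0$, we get $u=\tilde u$.

**Kernel.** Taking $\tilde u=u$ shows that $\zeta$ is ordered. Let $\phi\in\ker L$ be radial. The linear differences defined by $\sigma\zeta\pm(1-\sigma)\phi$, for $0<\sigma\le1$, have $\delta_i=2\sigma\lambda_i$. They are all ordered, by Lemmas 4 and 8. So each $\phi_i/u_i$ is constant. For $X_i=2u_i\phi_i$ this gives $BX=0$, so $\phi=0$. By Lemma 3, $\ker L=\mathcal T$.

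**Existence.** Testing with $U_1$ and $U_2$ gives

$$\gamma_1\le\mu_1,\qquad\gamma_2\le\mu_2\lambda_1/\lambda_2\le\beta,$$

and $\gamma_2<\mu_2\lambda_1/\lambda_2$ unless $\lambda_1=\lambda_2$. So $\beta\notin\Gamma$ means $\beta>\max\{\gamma_1,\gamma_2\}$. For such $\beta$ a positive solution exists, by Ambrosetti and Colorado [1] for $N=3$ and by Section 5 for $N\le2$.

**Nonexistence.** Suppose that $\beta\in\Gamma$ and that $u$ is a positive solution. Then either $\beta=\gamma_2$ or $\beta\le\gamma_1$.

If $\beta=\gamma_2$, then $\lambda_1=\lambda_2$ and $\beta=\mu_2$. The identity $W(\infty)=0$ gives $\mu_1=\beta$, which is excluded.

Let $\beta\le\gamma_1$. Then $\tilde\lambda_2:=-\inf\operatorname{spec}(-\Delta-\beta U_1^2)$ lies in $[0,\lambda_2]$. Put $\tilde u_1=U_1$ and $\tilde\lambda_1=\lambda_1$. Let $\tilde u_2$ be the regular radial solution of

$$-\Delta\tilde u_2=(\beta U_1^2-\tilde\lambda_2)\tilde u_2,\qquad\tilde u_2(0)=1 .$$

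If $\tilde\lambda_2>0$, this is the ground state. If $\tilde\lambda_2=0$, it is positive by Sturm's theorem, and superharmonic. In both cases $\tilde u_2>0$, $\tilde u_2'<0$, and both functions are bounded.

Write $\tilde Q_1=\mu_1U_1^2-\lambda_1$ and $\tilde Q_2=\beta U_1^2-\tilde\lambda_2$. Since $\beta\le\mu_1$, the function $\tilde Q_1-\tilde Q_2$ is nonincreasing. As in Lemma 7, $\tilde u_1/\tilde u_2$ is nonincreasing.

Now use (3), but with $X_2=(u_2^s)^2$. We again have $Y_i=s^2Q_i(sr)-\tilde Q_i(r)$, so (2) holds. The proof of Lemma 5 for large $s$ is unchanged. Moreover,

$$\delta_1=(s^2-1)\lambda_1,\qquad\delta_2\ge(s^2-1)\lambda_2 .$$

By Lemmas 4 and 8 the difference is ordered for all $s>1$, and hence for $s=1$. So (9) holds at $s=1$, where $Z=Du_2^2+\mu_1\delta_2>0$. But

$$\int_0^\infty Z\,d\nu_2=\beta\int_0^\infty Y_1\,d\nu_2\le0,$$

a contradiction. ∎

## 7. Proof of Theorem D

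Let $N=3$, and let $U$ be the positive radial solution of $-\Delta U+U=U^3$. All functions in this section are radial. Take

$$\mu_1=\lambda_1=1,\qquad\mu_2=1/\varepsilon,\qquad\lambda_2=\lambda,\qquad(u_1,u_2)=(u,\sqrt\varepsilon\,v).$$

The system becomes

$$-\Delta u+u=u^3+\varepsilon\beta v^2u,\qquad-\Delta v+\lambda v=v^3+\beta u^2v .$$

The solution $U$ is nondegenerate among radial functions [18]. So for small $h\in L^2$, the implicit function theorem gives a nondegenerate solution $u[h]\in H^1$ of $-\Delta u+u=u_+^3+hu$, of class $C^1$ in $h$, with $u[0]=U$. It is positive because $-\Delta+1-h>0$. It remains to find positive solutions of

$$-\Delta v+\lambda v=v^3+\beta\,u[\varepsilon\beta v^2]^2\,v.\tag{12}$$

### Part 1

Define

$$b(v)=\int U^2v^2,\qquad q_\beta(v)=\int(|\nabla v|^2+\lambda v^2)-\beta b(v),\qquad\tau=\inf_{\dot H^1\setminus\{0\}}\frac{\int|\nabla v|^2}{b(v)}\in(0,1).$$

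We use the same letters for the associated bilinear forms. For $\beta\le\tau$ and $\lambda>0$, the form $q_\beta$ is coercive on $H^1$. Since radial $H^1$ embeds compactly in $L^4$, the minimum

$$S=\min\{q_\beta(v):\|v\|_4=1\}$$

is attained. Scaling gives $S\le C\lambda^{1/4}$. We show that for small $\lambda$ the minimizer jumps as $\beta$ varies.

*Step 1: a decomposition.* The form $b$ is compact on $\dot H^1$, so $\tau$ is a simple isolated eigenvalue. Its positive eigenfunction $\psi$ satisfies $\psi=O(r^{-1})$ and $\psi'=O(r^{-2})$. Normalize $\|\psi\|_4=1$.

Put $\psi_\lambda=\psi\,\chi(\sqrt\lambda\,x)$, where $\chi$ is a cutoff equal to $1$ near $0$. As $\lambda\to0$, we have $\psi_\lambda\to\psi$ in $L^4$ and

$$\|\nabla(\psi-\psi_\lambda)\|_2^2+\lambda\|\psi_\lambda\|_2^2=O(\lambda^{1/2}).$$

Since $-\Delta\psi=\tau U^2\psi$, it follows that $q_\tau(\psi_\lambda)=O(\lambda^{1/2})$. For small $\lambda$, the spectral gap and the Gagliardo–Nirenberg inequality give

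$$q_\tau(z)\ge c\int(|\nabla z|^2+\lambda z^2)\ge c'\lambda^{1/4}\|z\|_4^2\qquad\text{if }b(z,\psi_\lambda)=0.\tag{13}$$

*Step 2: a dichotomy.* Consider minimizers $v$ along any sequence with $\lambda\to0$ and $\beta\in[\tau/2,\tau]$. Write $v=t\psi_\lambda+z$ with $b(z,\psi_\lambda)=0$. Since $b(v)$ is bounded, we may assume $t\to t_0$.

As $q_\tau(v)\le S$, the triangle inequality gives $q_\tau(z)=O(\lambda^{1/4})$. By (13), $z\to0$ in $\dot H^1$. Therefore $b(v)\to t_0^2\,b(\psi)$, and the Brezis–Lieb lemma gives $\|z\|_4^4\to1-t_0^4$.

By the Cauchy–Schwarz inequality, $q_\beta(\psi_\lambda,z)=q_\tau(\psi_\lambda,z)=O(\lambda^{3/8})$. Hence

$$S=t^2q_\beta(\psi_\lambda)+q_\beta(z)+O(\lambda^{3/8})\ge S\big(t^2\|\psi_\lambda\|_4^2+\|z\|_4^2\big)-O(\lambda^{3/8}).$$

If $t_0^2<1$, the equality and (13) give $S\ge c\lambda^{1/4}$. The inequality then gives $1\ge t_0^2+(1-t_0^4)^{1/2}$, so $t_0=0$. Thus every limit point of $b(v)$ is $0$ or $b(\psi)$.

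For $\beta=\tau$ we have $S=O(\lambda^{1/2})$, so the limit is $b(\psi)$. For $\beta=\tau/2$ we have $b(v)\le2S/\tau\to0$.

*Step 3: two minimizers.* Put $b_*=b(\psi)/2$. By Step 2 we can fix $\lambda$ so small that:

- no minimizer for any $\beta\in[\tau/2,\tau]$ has $b=b_*$;
- minimizers for $\beta=\tau/2$ have $b<b_*$;
- minimizers for $\beta=\tau$ have $b>b_*$.

Consider the set of $\beta$ that admit a minimizer with $b\le b_*$, and the corresponding set for $b\ge b_*$. Both are nonempty and, by compactness, closed. They cover $[\tau/2,\tau]$, so they intersect. Fix $\beta$ in the intersection.

*Step 4: persistence for $\varepsilon>0$.* Let $F(h)$ be the value of

$$\int\tfrac12\big(|\nabla u|^2+(1-h)u^2\big)-\tfrac14u^4$$

at $u=u[h]$. Then $F'(h)=-\frac12u[h]^2$, so $F$ is $C^2$. Equation (12) is the Euler–Lagrange equation of

$$\Phi_\varepsilon(v)=\tfrac12q_\beta(v)-\tfrac14\|v\|_4^4+\varepsilon^{-1}\big(F(\varepsilon\beta v^2)-F(0)-F'(0)[\varepsilon\beta v^2]\big).$$

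The last term tends to $0$ in $C^2$ on bounded subsets of $L^4$.

On the weakly compact set $\Sigma=\{w:\|w\|_4=1,\ q_\beta(w)\le4S\}$, define

$$\Psi_\varepsilon(w)=\max\{\Phi_\varepsilon(tw):\tfrac12\sqrt S\le t\le3\sqrt S\}.$$

For small $\varepsilon$ the maximum is attained at a unique, nondegenerate, interior point $t(w)$. The function $\Psi_\varepsilon$ is weakly lower semicontinuous, satisfies $\Psi_\varepsilon(|w|)=\Psi_\varepsilon(w)$, and converges uniformly to $q_\beta^2/4$.

By Step 3 and compactness, the infimum of $q_\beta$ on $\Sigma\cap\{b=b_*\}$ exceeds $S$. So for small $\varepsilon$, nonnegative minimizers of $\Psi_\varepsilon$ on $\Sigma\cap\{b\le b_*\}$ and on $\Sigma\cap\{b\ge b_*\}$ satisfy $b\ne b_*$ and $q_\beta<4S$. They are two distinct local minimizers on the unit sphere of $L^4$.

The corresponding functions $t(w)w$ are distinct critical points of $\Phi_\varepsilon$, and they are positive by the maximum principle. Since $\beta\le\tau<1=\mu_1<\mu_2$, this proves part 1.

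### Part 2

Take $\beta=1$. At $\varepsilon=0$, equation (12) reads $-\Delta v+\lambda v-U^2v=v^3$. We exhibit two branches $v_\lambda$ of nondegenerate positive solutions.

The lowest eigenvalue of $-\Delta-U^2$ is $-1$, with eigenfunction $U$. The Crandall–Rabinowitz theorem [11] gives a smooth branch

$$v=tU+O(t^3),\qquad\lambda=1+t^2\|U\|_4^4/\|U\|_2^2+O(t^4).$$

For small $t>0$, $v$ is the ground state of $-\Delta-U^2-v^2$, so it is positive. The linearization $-\Delta+\lambda-U^2-3v^2$ has a negative lowest eigenvalue. The rest of its spectrum is positive by continuity, so it is invertible. On this branch $\|v_\lambda\|_2\to0$ as $\lambda\downarrow1$.

For large $\lambda$, put $h_\lambda=\lambda^{-1}U^2(\cdot/\sqrt\lambda)$, so that $\|h_\lambda\|_2=O(\lambda^{-1/4})$. Then $v_\lambda(x)=\sqrt\lambda\,u[h_\lambda](\sqrt\lambda\,x)$ is a nondegenerate positive solution. It satisfies $\|v_\lambda\|_2\to0$ as $\lambda\to\infty$.

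Hence there are $\kappa>0$ and two disjoint compact intervals in $(1,\infty)$ on each of which $\|v_\lambda\|_2/\|U\|_2-\kappa$ changes sign. Replace $v^3$ by $v_+^3$ in (12) and apply the implicit function theorem. Both arcs of solutions persist for small $\varepsilon>0$. They remain positive because $-\Delta+\lambda-u^2>0$. Each arc contains a solution with $\|v\|_2/\|u\|_2=\kappa$.

These two solutions of (1) have the same mass ratio and different frequency ratios. A dilation multiplies both masses by $s^{-1}$ and preserves the frequency ratio. After dilating one of them, we obtain two distinct positive solutions with the same masses. ∎
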